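# $E(5|10)$ AND THE DOLBEAULT COHOMOLOGY OF INSTANTON MODULI SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the positive half of the exceptional Lie superalgebra $E(5|10)$, taken over $\mathbb C^4\times\mathbb C^*$, acts faithfully by Hecke correspondences on the Dolbeault cohomology of the moduli spaces of rank $r$ framed sheaves on the plane. For the plane and in every rank, this gives the creation half of the Dolbeault AGT correspondence proposed by Raghavendran and Williams. We also identify the cohomology of the symmetrized virtual structure sheaves of the Hilbert and Quot schemes of $\mathbb C^3$ with explicit vacuum modules. Nekrasov's formula for $K$-theoretic Donaldson–Thomas invariants is the character of this identification.

## 1. Introduction

Let $\mathcal M(r,n)$ be the moduli space of rank $r$ torsion-free sheaves on $\mathbb P^2$ with $c_2=n$, framed along the line at infinity. The AGT correspondence gives an action of a $W$-algebra on the equivariant cohomology of these spaces [MO, SV]. Neguț [N] studied its $K$-theoretic version on general surfaces, using Hecke correspondences which lift to derived categories. In this paper we ask which algebra these correspondences generate on the Hochschild homology of the derived categories, that is, on the Dolbeault cohomology:

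$$H_r=\bigoplus_{n,p,q\ge0}H^q\big(\mathcal M(r,n),\Omega^p\big)$$

Since $\mathcal M(r,n)$ is not compact, $H_r$ is much larger than singular cohomology. Consider the correspondence $\mathfrak Z=\{\mathcal F\supset\mathcal F'\}$ of pairs whose quotient has length 1. It has maps $p_-,p_+,p_S$ to $\mathcal M(r,n)$, $\mathcal M(r,n+1)$ and $\mathbb C^2$, and it carries the line bundle $\mathcal L=\Gamma(\mathcal F/\mathcal F')$. A polynomial form $\alpha\in\Omega^\bullet(\mathbb C^2)$ and an integer $k\geq0$ give a Hecke operator on $H_r$:

$$e(\alpha,k)=(-1)^n\,p_{+*}\big(p_S^*\alpha\cdot c_1(\mathcal L)^k\cdot p_-^*\big)\tag{1.1}$$

We will place these operators inside an exceptional Lie superalgebra. Take a smooth fivefold with a volume form $\mathrm{vol}$. Its divergence-free vector fields (even) and closed 2-forms (odd) form a Lie superalgebra. Vector fields act by Lie derivative, and the odd bracket is given by $\iota_{[\omega,\omega']}\mathrm{vol}=\omega\wedge\omega'$. For $\mathbb C^5$ this is the polynomial form of $E(5|10)$, one of the exceptional simple algebras in Kac's classification [K]. We write

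$$\mathfrak e=\bigoplus_{n\in\mathbb Z}\mathfrak e_n\ \supset\ \mathfrak e_+=\bigoplus_{n>0}\mathfrak e_n$$

for the algebra associated to $\mathbb C^4\times\mathbb C^*$ with $\mathrm{vol}=dx_1\wedge\dots\wedge dx_4\wedge\frac{dz}z$, graded by the weight in $z$.

**Theorem 1.1.** *For every $r\ge1$, the Lie superalgebra $\mathfrak e_+$ acts faithfully on $H_r$, with $\mathfrak e_k$ increasing $c_2$ by $k$. Each operator (1.1) is the action of an element of $\mathfrak e_1$ which does not depend on $r$. Up to sign, $e(1,k)$ is the action of the vector field $z\,(x_4^k\partial_4-kx_4^{k-1}z\partial_z)$.*

The vector fields in the theorem are Hamiltonian on the $(x_4,z)$-plane. They generate half of the classical limit of $W_{1+\infty}$, which is what singular cohomology detects [D2].

Now scale $x_3$ and $x_4$ simultaneously. The vector fields of weight 0 and the 2-forms of weight 1 form the superalgebra $E(3|6)$ of the threefold $\mathbb C^2\times\mathbb C^*$. Physically, $E(5|10)$ governs twisted 11d supergravity [RSW], and $E(3|6)$ is the conjectural symmetry of the twisted 6d theory behind AGT [RW]. Raghavendran and Williams conjectured, for the groups $GL_1$ and $SL_2$, that the modes of the 6d theory act on the coherent cohomology of instanton moduli spaces [RW, §1]; see also [R]. Theorem 1.1 constructs the positive modes of $E(3|6)$ for the plane, in all ranks, together with those of the ambient $E(5|10)$.

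Our second result determines a related module completely. Let $N_{r,n}$ be the smooth variety of tuples

$$(X_1,X_2,X_3,I)\in\mathfrak{gl}_n^3\times\mathrm{Hom}(\mathbb C^r,\mathbb C^n)$$

such that $\mathrm{Im}\,I$ generates $\mathbb C^n$ under the $X_i$, modulo $GL_n$. The Quot scheme of length $n$ quotients of $\mathcal O_{\mathbb C^3}^{\oplus r}$ is the critical locus of $W=\mathrm{tr}\,X_3[X_1,X_2]$. Up to a shift, the complex $(\Omega^\bullet,dW\wedge)$ is its symmetrized virtual structure sheaf in the sense of [NO]. Set:

$$F_r=\bigoplus_{n\ge0}F_{r,n},\qquad F_{r,n}=\mathbb H^*\big(N_{r,n},(\Omega^\bullet,dW\wedge)\big)$$

Each $\mathfrak e_n$ with $n\neq0$ is naturally a free $\mathbb C[x_1,\dots,x_4]$-module (see Subsection 2.1).

**Theorem 1.2.** *The algebra $\mathfrak e_+$ acts on $F_r$ by Hecke correspondences. Acting on the vector $1\in F_{r,0}$ induces an isomorphism:*

$$U(\mathfrak e_+)\big/U(\mathfrak e_+)\,\mathfrak k_r\ \cong\ F_r,\qquad\text{where}\quad\mathfrak k_r=\bigoplus_{n>0}x_4^{rn}\,\mathfrak e_n$$

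The coordinates $(x_1,x_2,x_3,\,u=zx_4,\,v=z^{-1})$ identify $\mathbb C^4\times\mathbb C^*$ with an open subset of $\mathbb C^5$, and $\mathrm{vol}$ with a constant form. They therefore give an embedding $E(5|10)\subset\mathfrak e$. We write $\Pi$ for change of parity.

**Corollary 1.3.** *(a) $F_1$ is the $\mathfrak e_+$-submodule generated by $1$ in the vacuum module $\mathbb V=U(\mathfrak e)\otimes_{U(E(5|10))}\mathbb C$. As a vector space:*

$$\mathbb V\cong F_1\otimes\mathrm{Sym}\big(\mathcal O(\mathbb C^3)\oplus\Pi\,(\mathcal O(\mathbb C^3)/\mathbb C)\big)$$

*(b) Let $t_a$ be the torus weight of $x_a$, with $t_1t_2t_3t_4=1$. After twisting each $F_{r,n}$ by a character of the torus, we have:*

$$\sum_{n\ge0}q^n\chi(F_{r,n})=\mathrm{PExp}\left[\frac{\sum_{a=1}^4(t_a^{-1}-t_a)}{\prod_{a=1}^4(1-t_a)}\cdot\frac{q\,(1-t_4^r)}{(1-q)(1-qt_4^r)}\right]$$

Part (b) is known. For $r=1$ it is Nekrasov's conjecture, proved by Okounkov [O], and for general $r$ see [FMR]. Nekrasov's formula has a striking feature: after multiplication by a perturbative factor, it becomes symmetric in the five weights of $\mathbb C^5$. Theorem 1.2 computes the cohomology groups themselves. Part (a) supplies the perturbative factor, and an action of $\mathfrak{sl}_5\subset E(5|10)$ which mixes Hilbert schemes of different numbers of points.

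Our tool is a Dolbeault version of the Hall algebra of Kontsevich and Soibelman [KS]. A closely related algebra, built from the coherent cohomology of points on $\mathbb C^4$, is constructed in [A4], together with a factorization property and a PBW theorem. Lemma 4.3(i, ii) and Proposition 5.4(i) are statements of that kind, and we claim no novelty for them. We prove them because the same arguments are needed for the modules. The idea of determining a Hall bracket from a Heisenberg algebra of derivations is due to Davison [D2]. A physical comparison of twisted matrix theory with twisted supergravity appears in [HP].

We do not prove the whole of the conjectures in [RW]. Two questions remain open here.

1. Can the action on $H_r$ be completed by annihilation operators? These should be indexed by compactly supported cohomology classes, and should produce a central extension.
2. What replaces Theorem 1.1 on the projective surfaces considered in [N]? We expect the relations to be corrected by the Chern classes of the surface.

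The paper is organized as follows.

- Section 2 collects the properties of $\mathfrak e$ that we need.
- Section 3 sets up Dolbeault cohomology with a potential.
- Section 4 constructs the Hall algebra, its two modules, and a hidden $SL_4$ symmetry.
- Section 5 determines the size of the Hall algebra and of $F_r$, using Hodge modules.
- Section 6 proves Theorems 1.1 and 1.2.

We work over $\mathbb C$. Tensor products, symmetric algebras and commutators are taken in the super sense. We write $V=\mathbb C^4$, with basis $e_1,\dots,e_4$.

## 2. The superalgebra $\mathfrak e$

**2.1.** For $n\neq0$, the even and odd elements of $\mathfrak e_n$ can be written uniquely as

$$\xi^{(n)}=z^n\Big(\xi-\frac{\mathrm{div}\,\xi}n\,z\partial_z\Big)\qquad\text{and}\qquad\alpha^{(n)}=d(z^n\alpha)$$

where $\xi$ is a vector field and $\alpha$ is a 1-form on $V$. Thus:

$$\mathfrak e_n\cong\mathcal O(V)\otimes(V\oplus\Pi V^*)$$

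Under this identification, $[fz\partial_z,-]$ is multiplication by $nf$, for any $f\in\mathcal O(V)$. We will use the following brackets, for $m,n>0$:

$$[(x_4\partial_4)^{(m)},\,z^n\partial_4]=-\frac{m+n}m\,z^{m+n}\partial_4\tag{2.1}$$

$$[z\partial_a,\,\xi^{(n)}]=\Big(\partial_a\xi+\frac{\mathrm{div}\,\xi}n\,\partial_a\Big)^{(n+1)}\tag{2.2}$$

**2.2.** Let $\mathfrak h\subset\mathfrak e_0$ be spanned by $\partial_a$, $x_az\partial_z$, $z\partial_z$ and the constant 2-forms on $V$. It is a Heisenberg superalgebra with center spanned by $z\partial_z$. For $n\neq0$, the quotient $U(\mathfrak h)/(z\partial_z-n)$ is the tensor product of the Weyl algebra of $V$ and the Clifford algebra of $\Lambda^2V^*\cong\Lambda^2V$. The space $\mathfrak e_n$ is its irreducible Fock module.

Call a map **equivariant** if it commutes with $\mathfrak h$ and $SL(V)$.

**Lemma 2.3.** *For $m,n>0$, every equivariant map $\mathfrak e_m\otimes\mathfrak e_n\to\mathfrak e_{m+n}$, of either parity, is a multiple of the bracket. The bracket is surjective, so $\mathfrak e_1$ generates $\mathfrak e_+$.*

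*Proof.* Denote the operators on the second factor by primes. The tensor product of the two Weyl–Clifford algebras is the product of the diagonal one and its commutant. The commutant is again a Weyl–Clifford algebra. It is generated by $x_a-x_a'$, $n\partial_a-m\partial'_a$ and $n\omega-m\omega'$, for constant 2-forms $\omega$. Hence

$$\mathfrak e_m\otimes\mathfrak e_n\cong\mathfrak e_{m+n}\otimes B,\qquad B\cong\mathrm{Sym}(V^*)\otimes(V\oplus V^*)\ \text{ as an }SL(V)\text{-module}$$

Equivariant maps correspond to $SL(V)$-invariant functionals on $B$. Up to scalar there is exactly one, coming from $V^*\otimes V$. The bracket is non-zero by (2.1), and it is surjective because $\mathfrak e_{m+n}$ is irreducible. $\square$

**Lemma 2.4.** *Every non-zero graded ideal of $\mathfrak e_+$ contains $z^k\partial_4$ for some $k$.*

*Proof.* The forms $\alpha^{(1)}$ span all 2-forms at every point. So the ideal contains a non-zero even element $\xi^{(n)}$.

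Formula (2.2) lowers the polynomial degree of $\xi$. If it gives $0$ for all $a$, taking the trace yields $\mathrm{div}\,\xi=0$, and then $\xi$ is constant. Hence the ideal contains $z^m\eta$ for some constant vector field $\eta\ne0$. Its bracket with $z\zeta$, for a suitable linear field $\zeta\in\mathfrak{sl}(V)$, is $z^{m+1}\partial_4$. $\square$

**Lemma 2.5.** *Let $E_n=\mathfrak e_n\cap E(5|10)$. Then $E_n=x_4^n\mathfrak e_n$ for $n>0$, $E_n=\mathfrak e_n$ for $n<0$, and $\mathfrak e_0/E_0\cong\mathcal O(\mathbb C^3)\oplus\Pi\,(\mathcal O(\mathbb C^3)/\mathbb C)$.*

*Proof.* We have $x_4=uv$. The regular functions on $\mathbb C^5$ of weight $n$ form the space $z^nx_4^{\max(n,0)}\mathcal O(V)$.

Let $n\neq0$. The field $\xi^{(n)}$ sends $x_a$, $u$, $v$ respectively to:

$$z^n\xi_a,\qquad z^{n+1}\Big(\xi_4-\frac{x_4\,\mathrm{div}\,\xi}n\Big),\qquad z^{n-1}\,\frac{\mathrm{div}\,\xi}n$$

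These are all regular if and only if $x_4^{\max(n,0)}$ divides $\xi$. Contraction with $z\partial_z=u\partial_u-v\partial_v$ shows that $\alpha^{(n)}$ is regular if and only if $z^n\alpha$ is. This gives the same divisibility condition on $\alpha$.

Let $n=0$. A field $\xi+gz\partial_z$ is regular if and only if $\xi_4$ vanishes on $x_4=0$. A closed form $\beta+dg\wedge\frac{dz}z$ is regular if and only if $g$ is constant on $x_4=0$. $\square$

## 3. Dolbeault cohomology with a potential

**3.1.** Let $\mathcal Y=[Y/G]$, where $Y$ is smooth and quasi-projective, and $G$ is a linear algebraic group with Lie algebra $\mathfrak g$. Let $W$ be a function on $\mathcal Y$. Consider the Cartan complex:

$$K(Y)=\big(\Omega_Y^\bullet\otimes\mathcal O(\mathfrak g),\ \iota_\varphi+dW\wedge\big)$$

Here linear functions of $\varphi\in\mathfrak g$ have degree 2, and $\iota_\varphi$ is contraction with the vector field of $\varphi$. We write $\mathrm{Dol}(\mathcal Y,W)$ for its $G$-equivariant hypercohomology.

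For $W=0$ this is the Hodge cohomology of the stack [T]. In general, $K(Y)$ is the exterior algebra of the cotangent complex of $\mathcal Y$ with $dW\wedge$ added to the differential. So $\mathrm{Dol}(\mathcal Y,W)$ does not depend on the presentation.

There are pull-backs and Künneth isomorphisms. The complex is acyclic away from the critical locus of $W$, so we may replace $\mathcal Y$ by any open neighborhood of that locus.

**3.2.** Let $f:Y'\to Y$ be a proper equivariant map of smooth varieties, and let $c=\dim Y-\dim Y'$. Transposing the pull-back of forms with respect to the wedge pairing gives:

$$f_\flat:\Omega^\bullet_{Y'}\longrightarrow f^*\Omega_Y^{\bullet+c}\otimes\omega_{Y'/Y}$$

An $f^*\Omega_Y^\bullet$-linear map with this target is determined by its top-degree component, and $f_\flat$ is the one which is the identity in top degree. It follows that $f_\flat$ commutes with $dW\wedge$ and with $\iota_\varphi$. Composing with the Grothendieck trace gives a push-forward of degree $2c$:

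$$f_*:\mathrm{Dol}(\mathcal Y',f^*W)\longrightarrow\mathrm{Dol}(\mathcal Y,W)$$

Push-forwards are functorial and compatible with external products. They satisfy the projection formula and transversal base change. As in the case $W=0$ [CR], each of these properties combines an identity between the bundle maps $f_\flat$ with the corresponding property of the trace. For $W=0$, all the operations are compatible with the classes of algebraic cycles.

**Lemma 3.3.** *Let $\mathcal B$ be a stack as above with a function $W_0$. Let $\sigma$ be a transversal section of a rank $c$ vector bundle $\mathcal E$, with zero locus $\mathcal B_0$. Put $\mathcal Y=\mathrm{Tot}\,\mathcal E^\vee$ and $W=W_0+\langle\sigma,-\rangle$. Let*

$$\mathrm{Th}:\mathrm{Dol}(\mathcal B_0,W_0)\longrightarrow\mathrm{Dol}(\mathcal Y,W)$$

*be pull-back to $\mathcal E^\vee|_{\mathcal B_0}$ followed by push-forward. Then:*

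*(i) $\mathrm{Th}$ is an isomorphism.*

*(ii) For $\beta\in\mathrm{Dol}(\mathcal B,W_0)$, the push-forward of $\beta$ along the zero section is $(-1)^c\,\mathrm{Th}(\beta|_{\mathcal B_0})$.*

*Proof.* First consider $W=ty$ on $\mathbb C^2$. The cohomology is spanned by $dt\wedge dy$. The classes of the two axes are represented in $\Omega^\bullet[W^{-1}]/\Omega^\bullet$ by $dt/t$ and $dy/y$. Their images under $dW\wedge$ are $dy\wedge dt$ and $dt\wedge dy$. So the two classes are non-zero and opposite.

In general, $\mathrm{Th}$ comes from a morphism of complexes of sheaves on $\mathcal B$. By filtering by the degree in $\varphi$, we may forget the group and work étale locally. Then $\sigma=(t_1,\dots,t_c)$ is part of a coordinate system, and $W_0=W_0|_{\mathcal B_0}+\sum t_ig_i$. After translating the fiber coordinates by the $g_i$, we have $W=W_0|_{\mathcal B_0}+\sum t_iy_i$. The Künneth formula now gives (i).

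The projection formula reduces (ii) to the case $W_0=0$ and $\beta=1$. By (i), the class of the zero section is then $\mathrm{Th}(g)$ for a class $g$ of degree 0, that is, a function on $\mathcal B_0$. The local computation gives $g=(-1)^c$. $\square$

## 4. Hecke correspondences

**4.1.** Let $\mathfrak X_n=[\mathfrak{gl}_n^3/GL_n]$, with the potential $W=\mathrm{tr}\,X_3[X_1,X_2]$, and set:

$$\mathcal A=\bigoplus_{n\ge0}\mathcal A_n,\qquad\mathcal A_n=\mathrm{Dol}(\mathfrak X_n,W)$$

Let $P\subset G=GL_{m+n}$ be the stabilizer of $\mathbb C^m$. Write $\mathfrak p=\mathfrak l\oplus\mathfrak n\subset\mathfrak g$ for the Levi decomposition of its Lie algebra. Pull-back and push-forward along

$$\mathfrak X_m\times\mathfrak X_n\longleftarrow[\mathfrak p^3/P]\longrightarrow\mathfrak X_{m+n}\tag{4.1}$$

define an even product on $\mathcal A$.

Let $\widetilde N_{r,n}$ be the vector bundle over $N_{r,n}$ obtained by adding a map $J\in\mathrm{Hom}(\mathbb C^n,\mathbb C^r)$. We give it the potential:

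$$\widetilde W=\mathrm{tr}\,X_3\mu,\qquad\text{where}\quad\mu=[X_1,X_2]+IJ$$

Consider the variety of points of $\widetilde N_{r,m+n}$ together with an $m$-dimensional subspace which is preserved by the $X_i$ and killed by $J$. It is proper over $\widetilde N_{r,m+n}$. Passing to the subspace and the quotient gives a smooth map to $\mathfrak X_m\times\widetilde N_{r,n}$, and the potentials agree. This correspondence defines an action of $\mathcal A$ on $\bigoplus_n\mathrm{Dol}(\widetilde N_{r,n},\widetilde W)$.

Omitting $J$ gives an action on $F_r$. In this case, acting on $1$ is the pull-back:

$$\rho:\mathcal A_n\longrightarrow F_{r,n}$$

The product and both actions are associative. Indeed, by smooth base change, either bracketing is computed on the space of two-step flags, as in [KS].

**4.2.** Let $\Sigma_n=\mathrm{Sym}^n\mathbb C$, and fix $i\in\{1,2,3\}$. The spectrum of $X_i$ makes $\mathcal A_n$ and $F_{r,n}$ into $\mathcal O(\Sigma_n)$-modules. For a divisor $D\in\Sigma_n$, a subscript $D$ will denote the tensor product with the completed local ring at $D$. If $a+b=n$, the product is $\mathcal O(\Sigma_n)$-linear, so it induces:

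$$\bigoplus_{D'+D''=D}(\mathcal A_a\otimes\mathcal A_b)_{(D',D'')}\longrightarrow(\mathcal A_n)_D\tag{4.2}$$

**Lemma 4.3.** *Suppose that $D'$ and $D''$ have disjoint supports. Then:*

*(i) The corresponding component of (4.2) is an isomorphism.*

*(ii) It agrees with the corresponding component of the opposite product.*

*(iii) There is an isomorphism $(F_{r,a}\otimes F_{r,b})_{(D',D'')}\cong(F_{r,n})_D$, compatible with (i) under $\rho$.*

*Proof.* By cyclic symmetry, take $i=1$. The locus $\Sigma^\circ\subset\Sigma_a\times\Sigma_b$ of disjoint pairs is étale over $\Sigma_n$. The base change of $\mathfrak X_n$ to $\Sigma^\circ$ parametrizes triples with a splitting $\mathbb C^n=\mathbb C^a\oplus\mathbb C^b$, such that $X_1$ is block diagonal with disjoint spectra.

This base change is a vector bundle over $(\mathfrak X_a\times\mathfrak X_b)|_{\Sigma^\circ}$. Its fiber $\mathfrak n^2\oplus\mathfrak n_-^2$ consists of the off-diagonal blocks of $X_2$ and $X_3$. Since $\mathrm{ad}\,X_1$ is invertible on these blocks, $W$ is the potential of the base plus a perfect pairing between $\mathfrak n^2$ and $\mathfrak n_-^2$.

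The relevant component of (4.1) is the subbundle $\mathfrak n^2$. For the opposite product it is $\mathfrak n_-^2$. So (i) and (ii) follow from Lemma 3.3, with $c=2ab$.

For (iii), add the map $I$ to this stack. The base change of $N_{r,n}$ is an open substack of the result, and so is the above vector bundle over $(N_{r,a}\times N_{r,b})|_{\Sigma^\circ}$. They contain the same critical points. Indeed, at a critical point all the $X_j$ are block diagonal, and the projector onto $\mathbb C^a$ is a polynomial in $X_1$. Hence they have the same Dolbeault cohomology. Now apply Lemma 3.3(i), and note that $\mathrm{Th}$ commutes with smooth pull-back. $\square$

**4.4.** Write $X_4=\varphi$ and $\mathfrak g=\mathfrak{gl}_n$. The Cartan complex of $\mathfrak X_n$ is:

$$K_{\mathfrak g}=\mathcal O(\mathfrak g\otimes V)\otimes S_{\mathfrak g},\qquad S_{\mathfrak g}=\Lambda^\bullet(\mathfrak g^3)^*$$

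Let $\xi\otimes e_4\wedge e_i$ act on $S_{\mathfrak g}$ by contraction with $\xi$ in the $i$-th slot. For $(i,j,k)$ a cyclic permutation of $(1,2,3)$, let $\xi\otimes e_j\wedge e_k$ act by multiplication with $\mathrm{tr}(\xi\,dX_i)$. This makes $S_{\mathfrak g}$ the spinor module of the quadratic space $\mathfrak g\otimes\Lambda^2V$. The differential is Clifford multiplication by:

$$\sum_{1\le a<b\le4}[X_a,X_b]\otimes e_a\wedge e_b\tag{4.3}$$

The simply connected group $SL(V)$ acts on $S_{\mathfrak g}$ through the spin group. This action commutes with $GL_n$ and preserves (4.3). Hence $SL(V)$ acts on $\mathcal A_n$. It preserves parity, though not the cohomological degree.

**Proposition 4.5.** *$SL(V)$ acts on $\mathcal A$ by algebra automorphisms.*

*Proof.* We rewrite the product so that the four matrices play the same role. The push-forward in (4.1) is taken along $f:Y=G\times_P\mathfrak p^3\to\mathfrak g^3$. Consider:

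$$\pi:\ Z=G\times_P(\mathfrak p\otimes V)\ \overset{j}\hookrightarrow\ Y\times\mathfrak g\ \xrightarrow{f\times1}\ \mathfrak g\otimes V$$

The subvariety $Z$ is the zero locus of $\varphi$, viewed as a regular section of the tangent bundle of $G/P$. The Koszul complex of this section is the subalgebra of $K(Y)$ generated by the forms pulled back from $G/P$. Reducing modulo its augmentation ideal gives the quasi-isomorphism $K(Y)\to j_*K_{\mathfrak p}$ which compares the two presentations of $[\mathfrak p^3/P]$. Here $K_{\mathfrak p}=\mathcal O_Z\otimes\Lambda^\bullet(\mathfrak p^3)^*$.

Compute $j^!$ using this Koszul complex. The adjunction map $K_{\mathfrak p}\to j^!K(Y)$ is then, up to sign, multiplication by the top form of $G/P$. Its composition with $f_\flat$ is a map:

$$K_{\mathfrak p}\longrightarrow\pi^!K_{\mathfrak g}\tag{4.4}$$

This map is linear over the forms on $\mathfrak g^3$, and it is the identity in top degree up to sign. It is therefore, up to sign, multiplication by the top conormal form of $\mathfrak p^3\subset\mathfrak g^3$. By transitivity of traces, $f_*$ is (4.4) followed by the trace for $\pi$.

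So the product is the composition of three maps:

- pull-back of functions along $\mathfrak p\otimes V\to\mathfrak l\otimes V$;
- a constant map $S_{\mathfrak l}\to S_{\mathfrak g}\otimes(\text{a line})$;
- the trace for $\pi$.

The first and third commute with $SL(V)$. The second identifies $S_{\mathfrak l}$, as a Clifford module for $\mathfrak l\otimes\Lambda^2V$, with the subspace killed by $\mathfrak n\otimes\Lambda^2V$. Such an identification is unique up to scalar, and $SL(V)$ has no non-trivial characters. So it commutes with $SL(V)$ as well. The same argument applies to the Künneth identification $S_{\mathfrak l}=S_{\mathfrak{gl}_m}\otimes S_{\mathfrak{gl}_n}$. $\square$

**4.6.** The algebra $\mathfrak h$ acts on $K_{\mathfrak g}$ as follows:

- $\partial_a$ differentiates along $X_a\mapsto X_a+t\cdot\mathrm{Id}$;
- $x_az\partial_z$ multiplies by $\mathrm{tr}\,X_a$, and $z\partial_z$ multiplies by $n$;
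- a constant 2-form $\omega$ acts by Clifford multiplication with $\mathrm{Id}\otimes\omega$, scaled by a constant independent of $n$.

These operators commute with the differential, because (4.3) is traceless and invariant under translations.

They act on $\mathcal A$ by derivations. This holds for $\partial_1$ because (4.1) is compatible with translations. It holds for multiplication by $\mathrm{tr}\,X_1$ and by $\mathrm{tr}\,dX_1$ by the projection formula. Proposition 4.5 gives the remaining cases, since $V$, $V^*$ and $\Lambda^2V$ are irreducible.

**4.7.** We now return to sheaves on the plane. At a critical point of $\widetilde W$, the matrix $X_3$ commutes with $X_1$ and $X_2$, and it kills $\mathrm{Im}\,I$. Hence $X_3=0$, and $\mathrm{Im}\,I$ generates $\mathbb C^n$ under $X_1,X_2$ alone.

Let $L_n$ be the variety of quadruples $(X_1,X_2,I,J)$ with this last property, modulo $GL_n$. Let $\mathcal V$ be its tautological bundle. We have shown that $\mathrm{Tot}(\mathrm{End}\,\mathcal V)\subset\widetilde N_{r,n}$ is an open neighborhood of the critical locus. By the ADHM construction [Nak], the section $\mu$ is transversal, with zero locus $\mathcal M(r,n)$. So Lemma 3.3 gives an isomorphism:

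$$\mathrm{Th}:H_r\ \xrightarrow{\ \sim\ }\ \bigoplus_n\mathrm{Dol}(\widetilde N_{r,n},\widetilde W)$$

Thus $\mathcal A$ acts on $H_r$. Note that $\mathcal A_1=\Omega^\bullet(\mathbb C^3)[x_4]$.

**Proposition 4.8.** *For $\alpha\in\Omega^\bullet(\mathbb C^2)$, the element $\alpha\,(\pm x_4)^k\in\mathcal A_1$ acts on $H_r$ by $e(\alpha,k)$. The sign is the one for which $\pm x_4$ is the first Chern class of the tautological line bundle on $\mathfrak X_1$.*

*Proof.* Let $C$ parametrize points of $L_{n+1}$ together with a line $\mathcal L\subset\mathcal V$. We require that $\mathcal L$ is preserved by $X_1,X_2$ and killed by $J$, and that $\mu$ vanishes on the quotient. The variety $C$ is smooth over $\mathcal M(r,n)\times\mathbb C^2$, of dimension $2rn+n+r+1$.

On $C$, the map $\mu$ is a section of the rank $n$ bundle $\mathcal E=\mathrm{Hom}(\mathcal V/\mathcal L,\mathcal L)$. Its zero scheme is $\mathfrak Z$, which is smooth of dimension $2rn+r+1$ (see [SV, §3]). So this section is transversal.

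Take a class $\beta$ on $\mathcal M(r,n)$, and let $\gamma=\alpha\cdot c_1(\mathcal L)^k\cdot\beta$ on $C$. Let $\mathfrak p\subset\mathrm{End}\,\mathcal V$ be the stabilizer of $\mathcal L$. By smooth base change, our element sends $\mathrm{Th}(\beta)$ to the push-forward of $\gamma$ along:

$$\mathrm{Tot}_C(\mathfrak p)\hookrightarrow\mathrm{Tot}_C(\mathrm{End}\,\mathcal V)\longrightarrow\mathrm{Tot}_{L_{n+1}}(\mathrm{End}\,\mathcal V)$$

The first map is the pull-back of the zero section of $\mathrm{End}\,\mathcal V/\mathfrak p=\mathcal E^\vee$, and the potential is pulled back from $\langle\mu,-\rangle$. By Lemma 3.3(ii), we may instead push forward $(-1)^n\gamma|_{\mathfrak Z}$ from $\mathrm{Tot}_{\mathfrak Z}(\mathrm{End}\,\mathcal V)$. The result is $(-1)^n\,\mathrm{Th}(p_{+*}(\gamma|_{\mathfrak Z}))$. $\square$

**Corollary 4.9.** *Let $a_0=1$ and $a_1=x_4$, as elements of $\mathcal A_1$. For all $k,r\geq1$, the element $(\mathrm{ad}\,a_1)^{k-1}a_0\in\mathcal A_k$ acts non-trivially on $H_r$.*

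*Proof.* Applying this element to $1$ gives the Hodge class of an algebraic cycle of codimension $rk-1$ on $\mathcal M(r,k)$.

In singular cohomology, let $\mathfrak q_k$ be the Heisenberg creation operators associated with the class $1$, and let $\mathfrak d=c_1(\mathcal V)$. Up to sign, our two Hecke operators are $\mathfrak q_1$ and $[\mathfrak d,\mathfrak q_1]$. They satisfy:

$$[[\mathfrak d,\mathfrak q_1],\mathfrak q_k]=\pm k\,\mathfrak q_{k+1}$$

For $r=1$ this is Lehn's theorem [L]. For general $r$ it follows from the cubic formula for $\mathfrak d$ in [MO, Chapter 14].

So the singular class of our cycle is a non-zero multiple of $\mathfrak q_k(1)$. By [Ba], it has non-zero degree on the punctual Quot scheme, which is projective of dimension $rk-1$. This degree can be computed in Hodge cohomology, on a resolution of singularities. Hence the Hodge class is non-zero. $\square$

## 5. Primitive classes

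**5.1.** The spectra of $X_1,X_2,X_3$ make $\mathcal A_n$ and $F_{r,n}$ into modules over $R_n=\mathcal O(\Sigma_n^3)$. Let $\Delta\cong\mathbb C^3$ be the locus where each of the three spectra is a single point. Write $\Gamma_\Delta$ for the submodule of elements supported on $\Delta$, and define the **primitive classes**:

$$\mathcal P=\bigoplus_{n>0}\mathcal P_n,\qquad\mathcal P_n=\Gamma_\Delta\mathcal A_n$$

Put $x_a=\frac1n\mathrm{tr}\,X_a$. Splitting off the scalar matrices gives:

$$\mathcal A_n=\Omega^\bullet(\mathbb C^3)[x_4]\otimes\mathcal A_n^0,\qquad\mathcal P_n=\Omega^\bullet(\mathbb C^3)[x_4]\otimes B_n\tag{5.1}$$

Here $\mathcal A_n^0$ is defined using $\mathfrak{sl}_n$ instead of $\mathfrak{gl}_n$. The subspace $B_n\subset\mathcal A_n^0$ consists of the elements supported where $X_1,X_2,X_3$ are nilpotent.

**Proposition 5.2.** *We have $\dim B_n=1$. Moreover, $\Gamma_\Delta F_{r,n}$ is a free $\mathbb C[x_1,x_2,x_3]$-module of rank $8rn$.*

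*Proof.* Let $\mathcal Q_k=\mathfrak{gl}_k^3/\!/GL_k$. Embed all the $\mathcal Q_k$ with $k\le n$ into one vector space $A$, using the traces of all non-empty cyclic words up to a large length. Then direct sum is addition in $A$, and $W$ is a linear function. Let $IC_k$ be the intersection Hodge module of $\mathcal Q_k$.

For a polarizable Hodge module $M$ on $A$, the associated graded $\mathrm{gr}^FM$ is a coherent sheaf on $T^*A$. Let $\mathsf D(M)$ be its derived restriction to the graph of $dW$. We use four known results.

**(a)** The sheaf $\mathrm{gr}^FM$ is Cohen–Macaulay. Its formation commutes with projective direct images, and these satisfy the decomposition theorem ([Sa, 2.3.7, 5.1.13, 5.3.1]; see also [PS]). In particular, for a projective map $\pi:N\to A$ from a smooth variety, there is an isomorphism of $\mathcal O(A)$-modules:

$$\mathrm{Dol}(N,\pi^*W)\cong\bigoplus_iH^*\,\mathsf D(\mathcal H^i\pi_*\mathbb Q_N)[-i]$$

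Similarly, $\mathsf D(\mathrm{add}_*(M\boxtimes M'))\cong\mathsf D(M)\otimes\mathsf D(M')$ whenever addition is finite on the product of the supports.

**(b)** For the projective map $\pi:N_{r,n}\to\mathcal Q_n$, we have:

$$\pi_*\mathbb Q\cong\big(IC_n[-\dim\mathcal Q_n]\otimes H^*(\mathbb P^{rn-1})\big)\oplus M'$$

where $M'$ is a sum of shifted and twisted direct summands of the modules $\mathrm{add}_*(IC_{n_1}\boxtimes\dots\boxtimes IC_{n_k})$, with $k\geq2$ and $\sum n_j=n$. This is [MR, Theorem 1.1 and §4]. The identity there is stated in the Grothendieck group, and it gives an isomorphism because both sides are pure.

**(c)** The vanishing cycles $\phi_WIC_n$ form the constant perverse sheaf on the locus $\mathbb C^3\subset\mathcal Q_n$ of scalar matrices [D1, Theorem 5.1].

**(d)** For a perverse sheaf and a function $W$, the graph of $dW$ meets the characteristic variety exactly over the union of the supports of the vanishing cycles $\phi_{W-w}$, $w\in\mathbb C$. At an isolated point of this union, the intersection multiplicity with the characteristic cycle is the dimension of the vanishing cycles [Ma].

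We claim that:

$$\mathsf D(IC_n)\cong\Omega^\bullet(\mathbb C^3)[3]\tag{5.2}$$

Let $A^0\subset A$ be the subspace where the words of length one have trace zero. Translation by scalar matrices gives $A\cong\mathbb C^3\times A^0$. Under this isomorphism, $W$ is pulled back from $A^0$, and $IC_n=\mathbb Q[3]\boxtimes IC_n^0$.

By (c), $\phi_WIC_n^0$ is one-dimensional and supported at the origin. By homogeneity, $\phi_{W-w}IC_n^0=0$ for $w\ne0$. By (d), the graph of $dW$ therefore meets the characteristic cycle of $IC_n^0$ in a single point, with multiplicity 1. Since $\mathrm{gr}^FIC_n^0$ is Cohen–Macaulay, the equations of the graph form a regular sequence on it. So $\mathsf D(IC_n^0)$ is a module of length 1, which proves (5.2).

By (a) and (5.2), the contribution of $M'$ to $F_{r,n}$ is a sum of direct summands of free $\mathcal O(\mathbb C^{3k})$-modules with $k\ge2$. These have no non-zero elements supported on $\Delta$. Hence:

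$$\Gamma_\Delta F_{r,n}\cong\Omega^\bullet(\mathbb C^3)\otimes H^*(\mathbb P^{rn-1})\,[3-\dim\mathcal Q_n]\tag{5.3}$$

This proves the second assertion. For the first, we show that:

$$\rho:\mathcal A_n\to F_{r,n}\ \text{ is an isomorphism in degrees }<r-1\tag{5.4}$$

Adding an arbitrary map $I$ to $\mathfrak X_n$ does not change its Dolbeault cohomology, because the center of $GL_n$ acts on $I$ and $dI$ with the same non-zero weight. The complement of $N_{r,n}$ in the resulting stack has codimension at least $r$. This gives (5.4).

Now let $r\to\infty$, and compare ranks in (5.1) and (5.3) degree by degree. We obtain $\dim B_n=1$. $\square$

**5.3.** The line $B_n$ is a submodule over $\mathcal O(\mathfrak{sl}_n\otimes V)^{GL_n}$, and it is homogeneous for the polynomial degree. So it is killed by the augmentation ideal. Conversely, every element killed by this ideal lies in $B_n$. This has two consequences.

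- $B_n$ is preserved by $SL(V)$, which must act on it trivially. So $\mathcal P_n$ is preserved by $\mathfrak h$ and $SL(V)$.
- An invariant function of $X_1,\dots,X_4$ acts on $\mathcal P_n$ through its restriction to scalar matrices.

In particular, $x_4^{rn}\mathcal P_n=(\det X_4)^r\,\mathcal P_n$. On $N_{r,n}$, the class $(\det X_4)^r$ is, up to sign, the top Chern class of $\mathcal V^{\oplus r}$. This bundle has the nowhere vanishing section $I$. Therefore:

$$\rho(\mathcal K)=0,\qquad\text{where}\quad\mathcal K=\bigoplus_{n>0}x_4^{rn}\,\mathcal P_n\tag{5.5}$$

We choose the following complement to $\mathcal K$ in $\mathcal P$:

$$\mathcal C=\bigoplus_{n>0}\mathcal C_n,\qquad\mathcal C_n=\bigoplus_{0\le j<rn}x_4^j\,\Omega^\bullet(\mathbb C^3)\otimes B_n$$

**Proposition 5.4.** *(i) $\mathcal P$ is a Lie subalgebra of $\mathcal A$, and $\mathcal A=U(\mathcal P)$.*

*(ii) The map $\rho$ induces an isomorphism $\mathcal A/\mathcal A\mathcal K\cong F_r$.*

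*Proof.* (i) Fix $i$ as in Subsection 4.2, and take $D\in\Sigma_{m+n}$ which is not a multiple of a point. Only disjoint pairs $(D',D'')$ contribute to $(\mathcal P_m\otimes\mathcal P_n)_D$. By Lemma 4.3(ii), the commutator vanishes on them. So $[\mathcal P_m,\mathcal P_n]$ is supported on $\Delta$, and $\mathcal P$ is a Lie subalgebra.

It remains to show that the symmetrized product

$$s_n:\mathrm{Sym}(\mathcal P)_n\longrightarrow\mathcal A_n$$

is an isomorphism. We use induction on $n$.

Suppose that $D=D'+D''$, with $D'$ and $D''$ disjoint and of positive degrees $a$ and $b$. The module $(\mathcal P_{n_1}\otimes\dots\otimes\mathcal P_{n_k})_D$ splits according to which factors are supported in $D'$ and which in $D''$. Thus:

$$(\mathrm{Sym}(\mathcal P)_n)_D=(\mathrm{Sym}(\mathcal P)_a\otimes\mathrm{Sym}(\mathcal P)_b)_{(D',D'')}$$

In any product, Lemma 4.3(ii) allows us to move the factors supported in $D'$ to the left. So Lemma 4.3(i) identifies $s_n$ with $s_a\otimes s_b$ at $D$. By induction, the kernel and cokernel of $s_n$ are supported on $\Delta$. The same is then true for the restriction of $s_n$ to $\mathcal D=\mathrm{Sym}^{\ge2}(\mathcal P)_n$.

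The $R_n$-module $\mathcal D$ is a direct summand of a sum of free $\mathcal O(\mathbb C^{3k})$-modules with $k\geq2$. The preimage of $\Delta$ in $\mathbb C^{3k}$ has codimension $3k-3\ge3$. Hence the local cohomology groups $H^0_\Delta(\mathcal D)$ and $H^1_\Delta(\mathcal D)$ vanish.

The first vanishing shows that $\mathcal D$ injects into $\mathcal A_n$. The second shows that $\Gamma_\Delta\mathcal A_n$ maps isomorphically onto $\mathcal A_n/\mathcal D$. So $\mathcal A_n=\mathcal D\oplus\mathcal P_n$, as required.

(ii) We first prove that $\rho$ is surjective. Take a homogeneous class $\beta\in F_{r,n}$ and an integer $r'\gg r$. Let $N^\circ\subset N_{r',n}$ be the open subset where the first $r$ vectors already generate $\mathbb C^n$. It is a vector bundle over $N_{r,n}$.

Take the closure of the graph of $N^\circ\to N_{r,n}$ inside $N_{r',n}\times_{\mathcal Q_n}N_{r,n}$, and resolve its singularities. We obtain a smooth variety with a map $g$ to $N_{r,n}$, and a proper map $f$ to $N_{r',n}$ which is an isomorphism over $N^\circ$. The two pull-backs of $W$ agree. The class $f_*g^*\beta$ restricts to $\beta$ on the zero section of $N^\circ$. By (5.4), this class comes from $\mathcal A_n$. Hence so does $\beta$.

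By (i) and (5.5), we now have two surjections:

$$\mathrm{Sym}(\mathcal C)\twoheadrightarrow\mathcal A/\mathcal A\mathcal K\twoheadrightarrow F_r$$

We show by induction on $n$ that their composition is bijective in degree $n$. Repeat the argument for (i), with $\mathcal C$ in place of $\mathcal P$, and use Lemma 4.3(iii). It gives:

$$F_{r,n}=\mathrm{Sym}^{\ge2}(\mathcal C)_n\oplus\Gamma_\Delta F_{r,n}$$

Since $\rho(\mathcal C_n)\subset\Gamma_\Delta F_{r,n}$, surjectivity forces $\mathcal C_n\to\Gamma_\Delta F_{r,n}$ to be onto. By Proposition 5.2, both sides are free $\mathbb C[x_1,x_2,x_3]$-modules of rank $8rn$. So this map is an isomorphism. $\square$

## 6. The $\mathfrak e_+$-action

**6.1.** It remains to identify the Lie superalgebra $\mathcal P$.

For $n=1$, the spinor $1\in\Lambda^\bullet(\mathbb C^3)^*$ is killed by $e_4\wedge V$. So the line it spans is fixed by the stabilizer of the line $\mathbb Ce_4\subset V$. Hence the even spinors form the representation $V$, with $1$ corresponding to $e_4$, and the odd spinors form $V^*$.

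By (5.1) and Subsection 5.3, $\mathcal P_n$ is therefore equivariantly isomorphic to $\mathfrak e_n$ or to $\Pi\mathfrak e_n$, according to the parity of $B_n$. In particular, there is an even equivariant isomorphism

$$\theta_1:\mathfrak e_1\longrightarrow\mathcal P_1=\mathcal A_1,\qquad\theta_1\big((x_4^k\partial_4)^{(1)}\big)=x_4^k\tag{6.1}$$

**Proposition 6.2.** *The map $\theta_1$ extends to an equivariant isomorphism of Lie superalgebras $\theta:\mathfrak e_+\to\mathcal P$.*

*Proof.* Suppose that we have an even equivariant isomorphism $\theta_n:\mathfrak e_n\to\mathcal P_n$. Consider the map:

$$\mathfrak e_1\otimes\mathfrak e_n\longrightarrow\mathcal P_{n+1},\qquad a\otimes b\longmapsto[\theta_1a,\theta_nb]$$

It is even. It is equivariant by Proposition 4.5 and Subsection 4.6. It is non-zero by Corollary 4.9, for which the case $r=1$ suffices.

Lemma 2.3 now shows that $B_{n+1}$ is even. It also gives a unique equivariant isomorphism $\theta_{n+1}:\mathfrak e_{n+1}\to\mathcal P_{n+1}$ such that $\theta_{n+1}[a,b]=[\theta_1a,\theta_nb]$. This defines $\theta$ by induction.

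Consider the elements $a\in\mathfrak e_+$ such that $\theta[a,b]=[\theta a,\theta b]$ for all $b$. By the Jacobi identity, they form a subalgebra. It contains $\mathfrak e_1$, so it is all of $\mathfrak e_+$ by Lemma 2.3. $\square$

**6.3.** *Proof of Theorem 1.1.* Compose $\theta$ with the action of $\mathcal A$ on $H_r$ from Subsection 4.7. The statements about Hecke operators follow from Proposition 4.8 and (6.1).

The kernel of the action is a graded ideal. If it were non-zero, it would contain some $z^k\partial_4$ by Lemma 2.4. By (2.1) and (6.1), $\theta(z^k\partial_4)$ is a non-zero multiple of $(\mathrm{ad}\,a_1)^{k-1}a_0$. This element acts non-trivially by Corollary 4.9, a contradiction. $\square$

*Proof of Theorem 1.2.* The element $x_4z\partial_z\in\mathfrak h$ acts as multiplication by $nx_4$ on both $\mathfrak e_n$ and $\mathcal P_n$. Since $\theta$ is equivariant, we have $\theta(\mathfrak k_r)=\mathcal K$. The theorem now follows from Proposition 5.4. $\square$

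*Proof of Corollary 1.3.* By Lemma 2.5, we have $\mathfrak k_1=\mathfrak e_+\cap E(5|10)$, and:

$$\mathfrak e/E(5|10)\cong\mathfrak e_+/\mathfrak k_1\ \oplus\ \mathcal O(\mathbb C^3)\ \oplus\ \Pi\,(\mathcal O(\mathbb C^3)/\mathbb C)$$

So (a) follows from Theorem 1.2 and the Poincaré–Birkhoff–Witt theorem.

For (b), let the torus scale $X_1,X_2,X_3$, and twist $\Omega^p$ by $t_4^p$ so that $dW\wedge$ is equivariant. On $\mathcal A_n$ this is the action of the diagonal torus of $SL(V)$, up to a character. Twist $F_{r,n}$ by the same character. Then $\rho$ commutes with the torus, and $F_r\cong\mathrm{Sym}(\mathfrak e_+/\mathfrak k_r)$ as torus modules. The supercharacter of $\mathfrak e_n/x_4^{rn}\mathfrak e_n$ is:

$$(1-t_4^{rn})\cdot\frac{\sum_a(t_a^{-1}-t_a)}{\prod_a(1-t_a)}$$

Multiplying by $q^n$ and summing over $n>0$ gives the formula. $\square$
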